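\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\CC{\mathbf{C}}\def\dd{\mathbf{d}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cX{\mathcal{X}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\eps{\varepsilon}\def\ls{\lesssim}
\newenvironment{state}[1]{\par\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}
\def\step#1{\par\medskip\noindent\textbf{#1}\ }
\def\qed{\ $\square$\par}

\title{The singular set of a $3$-dimensional area minimizer mod $2$ in $\R^N$\\
consists of analytic arcs and countably many points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the singular set of a $3$-dimensional area minimizing flat chain mod $2$ in Euclidean space, of any
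codimension, is the union of a real analytic $1$-manifold and a countable set. Along the $1$-manifold the chain consists of
analytic sheets crossing orthogonally. In particular the singular set is never a Cantor set and has no part of fractional
dimension. For this class of minimal submanifolds the result answers Simon's question about the Euclidean metric. It is
known to be false for $C^\infty$ metrics.

\noindent The proof identifies the variational problem that governs thin necks along a singular line, and combines it with a
unique continuation theorem for the failure of the sheets to cross orthogonally.
\end{abstract}

\section*{Introduction}

Simon \cite{Sim23} showed that, after a $C^\infty$ small change of the Euclidean metric, any closed subset of a suitable
subspace is the singular set of a stable minimal hypersurface. He pointed out that for the Euclidean metric the existence of
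gaps and of fractional dimensional parts in the singular set was open in every dimension. For minimizers the question goes
back to Almgren \cite[Problem 5.4]{Bro86}.

Here we settle the Euclidean question for $3$-dimensional area minimizers mod $2$, with no hypothesis on codimension,
density or tangent cones. We show that a singular point which is a limit of points of at least the same density lies on an
analytic singular arc. Minimizers mod $2$ are a principal example in Simon's theory of multiplicity one classes
\cite{Sim93}, \cite{Sim95}, and $3$ is the first dimension in which their singular set need not be discrete \cite{Fed70}.
The theorem cannot be extended to smooth metrics: Liu \cite{Liu21} constructed $3$-dimensional minimizers mod $2$ in smooth
$6$-manifolds whose singular set is any closed subset of a circle.

Rectifiability of the singular set is due to Simon \cite{Sim93}; see also \cite{NV20}. Simon obtained $C^{1,\alpha}$
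regularity assuming that there are no gaps at any scale, and under the same assumption Halavati and Spolaor \cite{HS26}
recently proved analyticity. Mazzeo and Parker \cite{MP26} constructed examples with analytic singular curves. In our setting
gaps cannot be excluded by an $\eps$-regularity theorem, since the smooth minimizers $\{z_1z_2=t\}\times\R$ converge to a
singular cone as $t\to0$. The closest earlier unique continuation theorem is Sz\'ekelyhidi's \cite{Sze21}, for hypersurfaces
that approach a fixed cylindrical cone to infinite order. Here the comparison surface is curved and is not given in advance.

The main theorem is stated in \S1. It is proved in \S3, contingent on a blow-up theorem (proved in \S\S4--5) and a theorem
on propagation of smallness (proved in \S6). Several devices are borrowed: Morgan's lower bounds for area by projections
\cite{Mor84}, three-annulus arguments in the manner of Simon, Widman's hole filling, analytic dependence on a dilation
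parameter as in the work of Aguilar--Combes and Angenent, and the subtraction of Taylor polynomials from a fundamental
solution, familiar from proofs of Carleman inequalities.

We do not settle the question for hypersurfaces, for integral currents, or in dimensions above $3$. We treat only the
Euclidean metric, and we do not show that the countable exceptional set is locally finite.

\section{Notation and Statement of Main Theorem}

$B_s(X)$ is the open ball of radius $s$ about $X$, and $B_s=B_s(0)$. We write $A\ls B$ for $A\le CB$, where $C$ depends only
on $N$ unless we say otherwise. A \emph{minimizer} in an open set $U\subset\R^N$ is a locally area minimizing rectifiable
chain mod $2$ without boundary in $U$. We identify it with its support $M$, and write $\mu$ for its area measure and $\Theta$
for its density. We use the following known facts.

\step{1.1} Minimizers are stationary varifolds of multiplicity one. A sequence of minimizers with locally bounded area
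subconverges to a minimizer, as chains, as varifolds and locally in Hausdorff distance \cite{Fed70}, \cite{Sim93}. By
Allard's theorem \cite{All72} the convergence is smooth near regular points of the limit.

\step{1.2} (Morgan \cite{Mor82}.) A $2$-dimensional minimizer is a smoothly immersed minimal surface whose sheets meet
orthogonally at isolated points. In particular a $2$-dimensional minimizing cone is a union of mutually orthogonal planes.

\medskip
Let $M$ be $3$-dimensional. We call $X_0$ a \emph{crossing point} if near $X_0$ the set $M$ is a union of $q\ge2$ embedded
real analytic minimal submanifolds, any two of which intersect exactly in one and the same analytic arc through $X_0$, and
whose tangent spaces along the arc are mutually orthogonal modulo its tangent line.

\begin{state}{1.3 Theorem (Main Theorem).}
Let $M$ be a $3$-dimensional minimizer in an open subset of $\R^N$. Every $X_0\in\sing M$ is either a crossing point or an
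isolated point of $\{\Theta\ge\Theta(X_0)\}$.

Consequently $\sing M$ is the disjoint union of an embedded real analytic $1$-manifold, consisting of crossing points, and a
relatively closed countable set.
\end{state}

The second assertion follows from the first. The crossing points are open in $\sing M$, and the points $X_0$ that are alone
in $B_{1/n}(X_0)\cap\{\Theta\ge\Theta(X_0)\}$ are $1/n$-separated.

\section{Systems of Minimal Graphs, and Necks}

Fix $q\ge2$. Points of $\R^N$ are written $(x,y)$, with $y\in\R$ and $x=(z_1,\dots,z_q,z_0)\in\C^q\times\R^{N-1-2q}$.
Let $P_i$ be the $z_i$-plane, $1\le i\le q$, and let
\[
\CC=\textstyle\bigcup_i P_i\times\R .
\]
A \emph{system} over $B_R$ is a $q$-tuple $w$ of smooth maps $w_i:(P_i\times\R)\cap B_R\to(P_i\times\R)^\perp$, and $G(w)$ is
the union of their graphs. It is \emph{$\kappa$-flat} if $|w(0)|\le\kappa R$ and $|Dw|\le\kappa$. It is \emph{minimal} if each
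$w_i$ solves the minimal surface system $\cM(w_i)=g^{mn}(Dw_i)D_mD_nw_i=0$. All our systems are $\kappa_0$-flat, for a small
$\kappa_0=\kappa_0(N)$. We use without comment the interior estimates and interior analyticity for $\cM$ \cite{Mor66}, and the
solvability of its Dirichlet problem with small data.

\step{2.1 The defect.} For each $y$ the contraction mapping principle gives unique $\zeta_i\in P_i$ such that $\zeta_i$ is the
$z_i$-component of $w_{i+1}(\zeta_{i+1},y)$, with indices mod $q$. Let $p_i(y)$ be the point of the $i$th graph over
$(\zeta_i,y)$. Let $\Pi_i(y)$ be the orthogonal projection onto the complement of $p_i'(y)$ in the tangent space of that graph.
The \emph{defect} of $w$ is the pair $(a,\beta)$, where
\[
a_i=p_i-p_1,\qquad \beta_{ij}=\Pi_i\Pi_j\quad(i\ne j).
\]
It vanishes identically exactly when the graphs cross orthogonally along a common curve.

\step{2.2 Remark.} Let $\tilde p_i$ be any curves in the graphs, $C^1$ close to the axis, and form $(\tilde a,\tilde\beta)$
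from them in the same way. After reparametrization by $y$, their coordinates solve the equations for the $\zeta_i$ up to an
error $O(\tilde a)$. So $a$ is controlled by $\tilde a$, and $\beta$ by $\tilde\beta,\tilde a,\tilde a'$. This holds also for
holomorphic extensions. Thus bounds for the defect survive small rotations of the coordinates, up to a constant factor and a
shrinking of the domain.

\step{2.3 The height.} Put
\[
h(M,w;B)=\Bigl(\int_{B}\dist^2(X,G(w))\,d\mu\Bigr)^{1/2}+\sup_{M\cap B}\dist^2(X,G(w)).
\]
Suppose $M$ is close to $\CC$ in $B$, and $h,|a|\le\delta$. Then in a slightly smaller ball, outside the tube of radius
$\Lambda_0\sqrt\delta$ about the curve $p_1$, $M$ consists of $q$ graphs of small gradient. Here $\Lambda_0=\Lambda_0(N)$. This
follows from 1.1 by induction over dyadic distances from the curve. Two minimal systems with these bounds differ by $O(\delta)$
in $L^2$ outside the tubes and by $O(\sqrt\delta)$ pointwise inside them. Hence they differ by $O(\delta)$, with all
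derivatives, on smaller balls.

\begin{state}{2.4 Lemma.}
For each $\eps\in(0,\frac12)$ there is $\kappa>0$ with the following property. For complex boundary data $\varphi$ of
$C^{2,1/2}(\partial B_1)$ norm less than $\kappa$, the defect of the small minimal system with boundary values $\varphi$
extends holomorphically to $\{y\in\C:|y|<1-\eps\}$. It is bounded there by $1$ and depends holomorphically on $\varphi$.
\end{state}

\noindent\textbf{Proof:} Let $\phi(s)$ decrease from $1$ for $s\le1-\eps/2$ to $0$ near $s=1$. For $t\le0$ pull $\cM$ back by the
diffeomorphism $X\mapsto e^{t\phi(|X|)}X$ of the unit ball of $\R^3$. The resulting operator is holomorphic in $t$ near
$\{\operatorname{Re}t\le0\}$. Its linearization at $0$ has symbol proportional to
$(1+ts\phi')^{-2}\xi_{\rm rad}^2+|\xi_{\rm tan}|^2$, which is elliptic since $\operatorname{Re}(1+ts\phi')\ge1$. The Dirichlet
problem has index $0$. It has no kernel, because the regular solutions with separated variables are $(e^{t\phi(s)}s)^nY_n$,
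with $Y_n$ a spherical harmonic.

Fix a large $T$. The implicit function theorem gives small solutions $W(t,X)$, holomorphic in $\varphi$ and in $t$, for
$-T\le\operatorname{Re}t\le0$ and $|\operatorname{Im}t|\le4$. For real $t$ and $|X|<1-\eps/2$ we have $W(t,X)=w(e^tX)$. By
interior analyticity, $W$ is holomorphic and small for $X$ in a fixed complex neighborhood of $(0,y_0)$, where $y_0=1-\eps$.
Define $w(\zeta,e^ty_0)=W(t,e^{-t}\zeta,y_0)$. For $\operatorname{Re}t$ near $-T$ this is the Taylor series of $w$ at $0$, so it is
$2\pi i$-periodic in $t$. Thus $w$ is holomorphic and small for $|\zeta|<c(\eps)$, $|y|<1-\eps$. Now carry out 2.1 with the
complex bilinear inner product.\qed

\step{2.5 Hadamard's fundamental solution.} The linearization of $\cM$ at a minimal system is analytic and has scalar principal
part. Hadamard's construction in odd dimensions (\cite[Book II]{Had23}; see \cite{Gun88} for systems) converges on a ball whose
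radius depends only on the analytic bounds for the coefficients. After scaling, this says the following. There is $R_0\ge100$
such that, if $w$ is minimal and $\kappa$-flat over $B_{R_0}$, then the linearization has on $B_4$ a fundamental solution
\[
E(X,X')=U(X,X')\,\Gamma^{-1/2},\qquad \Gamma=\textstyle\sum A_{mn}(X,X')(X-X')_m(X-X')_n .
\]
Here $U$ and $A$ are holomorphic for complex $X,X'$ of length less than $4$, with $|U|\ls1$ and $|A-I|\ls\kappa$.

\step{2.6 Necks.} A \emph{dipole} on $P_i$ is a function $c_iz/|z|^2$, where $c_i:P_i\to(P_i\times\R)^\perp$ is real linear.
Let $\cX$ be the set of $c=(c_1,\dots,c_q)$ of the following kind. Some of the indices are matched in disjoint pairs. For a
matched pair, $c_i:P_i\to P_j$ is a multiple of an isometry and $c_j=c_i^T$. For an unmatched index, $c_i=0$. Thus $\cX$ is a
finite union of linear spaces; we give it the Hilbert--Schmidt norm. The graphs of the dipoles of $c\in\cX$ form a surface
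$\Sigma(c)$, which is a union of planes $P_i$ and of conics $z_iz_j=\text{const}$ or $z_i\bar z_j=\text{const}$.

\begin{state}{2.7 Lemma.}
Let $b\in C^1$, and let $c$ minimize $\int\frac12|c'|^2-b\cdot c$ among $W^{1,2}$ paths in $\cX$ with the same endpoints. Then
\[
\bigl(\tfrac12|c'|^2+b\cdot c\bigr)'=b'\cdot c,\tag*{\rm(i)}
\]
and $|c'|$ is Lipschitz with constant $\sup|b|$. For intervals $I\subset I'$ of lengths $s\le s'$,
\[
\min_I|c'|\ls s^{-3/2}\|c\|_{L^2(I)}+s\sup_I|b|,\qquad
\sup_{I'}|c|\ls s's^{-3/2}\|c\|_{L^2(I)}+s'^2\sup_{I'}|b|.\tag*{\rm(ii)}
\]
If $c$ vanishes at both ends of $I$, then $\int_I|c'|^2=\int_Ib\cdot c$.
\end{state}

\noindent\textbf{Proof:} Reparametrization gives (i), hence $|(|c'|^2)'|\le2|b||c'|$. Choose points in the outer thirds of $I$
at which $|c|\ls s^{-1/2}\|c\|_{L^2(I)}$, and compare $c$ with the broken line through $0$. This gives the first inequality in
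(ii), and the second follows by integration. For the last assertion compare $c$ with $(1+t)c$.\qed

\section{Proof of the Main Theorem}

We need two theorems, which are proved in \S5 and \S6. The first says that, to first order, a minimizer near $\CC$ consists of
smooth sheets together with necks, and that the necks solve the problem of Lemma 2.7. We omit the index of sequences.

\begin{state}{3.1 Theorem (Blow-up).}
Let minimizers $M$ converge to $\CC$ in $B_{20}$, let minimal systems $w$ over $B_{20}$ converge to $0$ in $C^1$, and let
$\delta\to0$. Put $\Phi=\log(1/\delta)$, and suppose
\[
h(M,w;B_{16})\le\delta,\qquad \|a\|_{C^{12}[-16,16]}\le\delta,\qquad\|\beta\|_{C^{12}[-16,16]}\le\delta\sqrt\Phi .
\]
Then there are minimal systems $w'$ over $B_{10}$, with $|w'-w|\ls\delta$, such that
\[
\dist(X,G(w'))\ls\delta\,\Phi^{-1/2}\quad\text{on }M\cap B_9\cap\{|x|\ge\tfrac18\},\tag*{\rm(i)}
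\]
and, along a subsequence, $\beta/(\delta\sqrt\Phi)\to\beta^*$ and
\[
\sup_{M\cap B_9}\dist^2(X,G(w'))=o(\delta),\qquad
\delta^{-2}\dist^2(X,G(w'))\,\mu\rightharpoonup|c|^2\,dy\ \text{ in }B_9.\tag*{\rm(ii)}
\]
Here $dy$ is length on the axis, and $c:(-9,9)\to\cX$ is a minimizer as in Lemma 2.7, with
$b\cdot c=\sqrt{2\pi}\sum_{i\ne j}\langle\beta^*_{ji},c_i\rangle$.
\end{state}

Isometries span the real linear maps $P_i\to P_j$. So $b(y)$ annihilates $\cX$ only if $\beta^*(y)=0$.

Say that $M$ is \emph{$\delta$-close} in $B_s$ to a minimal system $w$ over $B_s$ if in $B_s$ each of $M$ and $G(w)$ lies
within $\delta s$ of the other, and if $|a|\le\delta s$ and $|\beta|\le\delta$ for real $|y|\le s/2$.

\begin{state}{3.2 Theorem (Propagation of smallness).}
There is $A=A(N)$, and for each $p\ge1$ there is $\kappa=\kappa(N,p)>0$, with the following property. Let $k\ge1/\kappa$ be an
integer, let $0<\sigma\le\frac1{100}$, and let $M$ be a minimizer in $B_{R_0}$ with all density ratios at most $q+1$. Suppose:

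{\rm(i)} for each $s\in[\sigma,R_0]$, $M$ is $e^{-k/p}$-close in $B_s$ to a $\kappa$-flat minimal system;

{\rm(ii)} $M$ is $\sigma^{Ak}$-close in $B_\sigma$ to a $\kappa$-flat minimal system.

\noindent Then $M$ is $e^{-k/6}$-close in $B_{1/2}$ to a minimal system.
\end{state}

\noindent\textbf{Proof of Theorem 1.3:} Let $X_0=0$ and $Z=\{\Theta\ge\Theta(0)\}$. Suppose that $X_j\in Z$ and
$0<r_j=|X_j|\to0$. By monotonicity, whenever $X\in Z$, $X\to0$ and $r\to0$, the rescalings $(M-X)/r$ subconverge to cones of
density $\Theta(0)>1$. A limit of $M/r_j$ has a second point of this density, so it is a cylinder. By 1.2 it is a rotation of
$\CC$, with $q=\Theta(0)\ge2$.

\step{Step 1. A three-annulus inequality.} For $X\in Z$ let $\dd(X,r)$ be the infimum of those $\delta\in(0,\frac12)$ for
which some rotation of $(M-X)/r$ admits a $\kappa_0$-flat minimal system over $B_2$ with height at most $\delta$ in $B_1$, and with
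\[
|a|\le\delta,\qquad|\beta|\le\delta\sqrt{\log(1/\delta)}\qquad\text{for complex }|y|\le1.
\]
If there is no such $\delta$, put $\dd=\frac12$. Throughout, $X$ is near $0$ and $r$ is small. Since the rescalings are nearly
conical,
\[
\dd(X,sr)-\dd(X,r)\to0\quad\text{as }X\to0,\ r\to0,\ \text{locally uniformly in }s>0.\tag{3.3}
\]

Consider a sequence with $\dd(X,r)=O(\delta)$ and $\delta\to0$. The limit cone is a cycle mod $2$ of density $q$ carried by $q$
smooth graphs with zero defect, so after a rotation it is $\CC$. By 2.2, Theorem 3.1 applies after a fixed change of scale. By
Lemma 2.4 we may assume that $a(w')/\delta\to a^*$ and $\beta(w')/(\delta\sqrt\Phi)\to\beta^*$ on a fixed complex disc
$|y|\le2s_0$. Put
\[
\cN(y_0,s)=\sup_{y\in\C,\ |y-y_0|\le s}\bigl(s^{-1}|a^*|+|\beta^*|\bigr)+s^{-5/2}\|c\|_{L^2(y_0-s,\,y_0+s)}.
\]
If points $X'\in Z$ converge after rescaling to $(0,y_0)$, and $|y_0|+s\le s_0$, then
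\[
\cN(y_0,s/4)\ls\liminf\dd(X',sr)/\delta\le\limsup\dd(X',sr)/\delta\ls\cN(y_0,s).\tag{3.4}
\]
For the upper bound use $w'$. For the lower bound let $w''$ be a competitor at scale $s$ with value at most $t\delta$,
rewritten in the present coordinates by 2.2. By 2.3, $(w''-w')/\delta$ subconverges smoothly to some $v$. By 3.1, the normalized
squared distance to $G(w'')$ converges to the sum of the mutually singular measures $|c|^2dy$ and $|v|^2d\mu_{\CC}$. So $c$ and
$v$ are $O(t)$ at scale $s$. Lemma 2.4 then bounds $a^*$ and $\beta^*$.

Let $\gamma>-1$ be a non-integer, and take $\delta=\dd(X,r)$. Split the expansions of $a^*/y$ and $\beta^*$ at the exponent
$\gamma$, and use 2.7(ii) for $c$. This gives, uniformly over such blow-ups,
\[
\cN(0,\Lambda^{-1})\le o(1)\bigl(\Lambda^{-\gamma}+\Lambda^{\gamma}\cN(0,\Lambda^{-2}/4)\bigr)\quad\text{as }\Lambda\to\infty.
\]
By (3.4) there are therefore $\Lambda\ge4$ and $\delta_0>0$, depending on $\gamma$, such that $\dd(X,r)\le\delta_0$ implies
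\[
\dd(X,r/\Lambda)\le\tfrac12\max\bigl\{\Lambda^{-\gamma}\dd(X,r),\ \Lambda^\gamma\dd(X,r/\Lambda^2)\bigr\}.
\]
In particular the inequality
\[
\dd(X,r/\Lambda)>\Lambda^{-\gamma}\dd(X,r)\tag{3.5}
\]
passes from $r$ to $r/\Lambda$ as long as $\dd(X,r)\le\delta_0$.

For $\gamma=-\frac12$, (3.5) would force $\dd$ to cross the level $\delta_0$ with a jump of at least $\delta_0/2$, contrary to
(3.3). So for this $\gamma$ it never holds when $\dd\le\delta_0$. Hence $\cN(y_0,s)=O(s^{-1/2})$ as $s\to0$, for $y_0$ as in (3.4).
By 2.7(ii),
\[
a^*(y_0)=0,\qquad c(y_0)=0,\qquad|c'|(y_0)=0.\tag{3.6}
\]

\step{Step 2. $\dd(r):=\dd(0,r)$ is $O(r^n)$ for every $n$.} Suppose not. We claim that there are non-integers
$-1<\gamma_1<\gamma_2\le\gamma_1+1$ and a constant $C_1$ such that $\dd(r_j)>0$ and
\[
\limsup_{j\to\infty}\dd(sr_j)/\dd(r_j)\le C_1\max\{s^{\gamma_1},s^{\gamma_2}\}\qquad\text{for all }s>0.\tag{3.7}
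\]
By the upper bound in (3.4), it is enough to show that (3.5) fails for $\gamma_1$ and holds for $\gamma_2$ along geometric
sequences of scales comparable to $r_j$.

If $\dd(r)\to0$, choose $\gamma_1,\gamma_2$ on either side of $\liminf\log\dd(r)/\log r$, which is finite. The persistence of (3.5)
gives both assertions. Otherwise take $\gamma_1=-\frac12$ and $\gamma_2=\frac12$. Fix a small $\theta>0$, and consider the first
scale $\Lambda^nr_j$, $n\ge0$, at which $\dd>\theta$. Since $\dd(r_j)\to0$, (3.3) shows that $n\to\infty$, that this scale tends to
$0$, and that (3.5) holds there for $\gamma_2$. It then persists down to the scales comparable to $r_j$. This proves (3.7).

Fix a large $R$ and blow up at scale $Rr_j$, with $\delta=\dd(r_j)$. Use $r_j$ as the unit of length, with $X_j/r_j\to(0,1)$. With
constants independent of $R$, the limit satisfies
\[
\cN(0,1)\ge C^{-1},\qquad\cN(0,s)\le C\max\{s^{\gamma_1},s^{\gamma_2}\}\quad(s\le s_0R/4),
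\]
and (3.6) holds at $0$ and $1$. Let $R\to\infty$ along a subsequence. Then $a^*\to a_0y^{n+1}$ and $\beta^*\to\beta_0y^n$, where
$n\ge0$ is the integer in $(\gamma_1,\gamma_2)$. If there is no such integer, both limits are zero and we put $n=0$. Since $a^*(1)=0$
we have $a_0=0$.

Multiply 2.7(i) by $y$ and integrate over $(0,1)$. Using (3.6) and $\int_0^1|c'|^2=\int_0^1b\cdot c$, we obtain
\[
\bigl(n+\tfrac32\bigr)\int_0^1|c'|^2=\int_0^1(nb-yb')\cdot c .
\]
As $nb-yb'\to0$, it follows that $c\to0$ in $W^{1,2}(0,1)$. If $\beta_0\ne0$, a small multiple of a suitable path in $\cX$ would
have energy bounded above by a negative constant, contradicting the minimality of $c$. So $\beta_0=0$. Now 2.7(ii) gives
$\cN(0,1)\to0$, a contradiction.

\step{Step 3. Continuation.} By Step 2 and 2.3, the approximating sheets at scales $r$ and $r/2$ differ by $O(r^n)$ for every $n$.
So their tangent planes converge. After one fixed rotation, $M$ is $O(r^n)$-close in $B_r$ to an $o(1)$-flat minimal system, for every
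$n$, as $r\to0$.

Fix integers $L\ge200A$ and $K\ge320R_0$. Put $p=40L^K$, take $\kappa$ from Theorem 3.2, and let $\delta_j=\exp(-L^j)$. Let
$Q_\rho=\{|y|<\rho,\ \max_{0\le i\le q}|z_i|<\rho\}$. Say that \emph{level $j$ holds on $Q_\rho$} if there is a system $w$ over
$Q_\rho$, not necessarily minimal, such that $M\cap Q_\rho$ and $G(w)$ are within $\delta_j$ of each other and
\[
|Dw|\le(1-1/j)\kappa/2,\qquad |a|,\ |\beta|,\ \|\cM(w)\|_{C^{0,1/2}}\le\delta_j .
\]
Start with a small $\rho_1$, and let $\rho_j$ be the supremum of those $\rho\le\rho_{j-1}$ for which level $j$ holds. If
$\lim\rho_j>0$, the systems converge near $0$ to a minimal system with zero defect whose graph is $M$. Then $0$ is a crossing point,
as required. So suppose that $\rho_j\to0$.

Put $g_j=\rho_j-\rho_{j+1}$ and $f_j=\delta_{j-K}^{1/100}$. There are arbitrarily large $j$ with
\[
K\max\{g_j,f_j\}\le g_{j-1}+\dots+g_{j-K}=\rho_{j-K}-\rho_j.\tag{3.8}
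\]
Indeed, Step 2 gives $\rho_j\ge\exp(-o(L^j))$, so $g_i\ge f_i^{1/2}$ for infinitely many $i$. If (3.8) failed for all $j$ beyond such
a large $i$, induction would give $g_j>g_i/K$ for all $j>i$. This is impossible, since $\sum g_j<\infty$.

Take a large $j$ satisfying (3.8), and put $r=20\max\{g_j,f_j\}$ and $k=20L^j$. On a ball well inside $Q_{\rho_i}$, the system of
level $i$ may be replaced by the minimal system with the same boundary values, with error $O(\delta_i)$.

Suppose first that $r\le\rho_{j+1}$. Apply Theorem 3.2, with unit of length $r$ and $\sigma=\frac1{100}$, at the two points
$p_1(\pm(\rho_{j+1}-r/20))$ of the system of level $j+1$. Hypothesis (ii) comes from level $j+1$. Hypothesis (i) comes from level
$j-K$, by (3.8). We obtain two minimal systems to which $M$ is $\delta_j^3$-close in balls of radius $r/2$.

At distance at least $r/100$ from the curve $p_1$, $M$ is itself a union of $q$ minimal graphs. Use a partition of unity at scale $r$
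to patch these graphs, the two new systems, and the system of level $j+1$. The result is a system over $Q_\rho$, where
$\rho=\rho_{j+1}+r/10>\rho_j$, with all errors at most $C\delta_j^3r^{-5}\le\delta_j$. It is within $\delta_{j-K}^{1/2}$ in $C^1$ of
the system of level $j-K$. So every level $i$ with $j-K<i\le j$ holds on $Q_\rho$. This contradicts the definition of $\rho_j$.

If $r>\rho_{j+1}$, apply Theorem 3.2 at the origin with unit of length $8r$. By Step 2, (ii) holds for sufficiently small $\sigma$.
Hypothesis (i) follows from level $j-K$ at radii above $\delta_{j-K}^{1/4}$, and from Step 2 at smaller radii. We reach the same
contradiction, with $\rho=2r>\rho_j$.\qed

\section{Area Estimates}

In this section and the next we assume the hypotheses of Theorem 3.1.

\step{4.1 Coordinates.} Translate the slice of the $i$th graph at height $y$ by $-a_i(y)$, so that all the sheets contain the curve
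$p_1$. From now on let $y$ be arclength on this curve. Parametrize the sheets by maps $F_i(z,y)$ close to the inclusions, with
$F_i(0,y)=p_1(y)$ and with $D_zF_i(0,y)$ an isometry into $p_1'(y)^\perp$. Symmetric orthonormalization of these $q$ isometries changes
the $i$th by
\[
A_i=-\tfrac12\delta\sqrt\Phi\,\Bigl(\textstyle\sum_{j\ne i}\beta^*_{ji}+o(1)\Bigr).
\]
Let $\psi(r)$ be a fixed smooth function of $\Phi^{-1}\log r$, equal to $1$ for $r\le\delta^{1/50}$ and to $0$ for $r\ge\delta^{1/100}$.
Replace $F_i$ by $F_i+\psi(|z|)A_iz$. The new sheets lie within $O(\delta)$ of $G(w)$ and cross orthogonally.

The map $p_1(y)+\sum_i(F_i(z_i,y)-p_1(y))+\nu(y)z_0$, where $\nu$ is an orthonormal frame for the remaining directions, carries $\CC$ to
the new sheets. The pulled-back metric $g$ is Euclidean on the axis. Let $g^1$ be the part of its Taylor expansion that is linear in $x$.
We may assume that $g^1$ has no components between two different blocks among $z_0,\dots,z_q$.

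To arrange this, compose with $x_l\mapsto x_l+\frac12\sum Q_{l,mn}(y)x_mx_n$, where $Q_{l,mn}=0$ if $m,n$ are in the same block. This
fixes $\CC$ and adds $Q_{l,mn}+Q_{m,ln}$ to $\partial_ng_{lm}$. If $l,n$ lie in one block and $m$ in another, take
$Q_{l,mn}=Q_{l,nm}=-\partial_ng_{lm}$. If the three blocks are distinct, take minus the Christoffel symbol.

We work in these coordinates. They tend to the identity in $C^6$, and $M$ minimizes $g$-area. Norms without a subscript are Euclidean.
Put $r=\max_{i\ge1}|z_i|$. The $g$-mean curvature of $P_i\times\R$ satisfies
\[
\begin{gathered}
H=2\psi'(r)A_iz/r+H',\qquad \|H\|_{L^2}\ls\delta,\qquad\|H'\|_{L^2(r\le s)}\ls\delta s+o(\delta),\\
|H|+|\partial_yH|+r|DH|\ls\delta/r,\qquad |H|\ls\delta\sqrt\Phi\ \text{ on the axis}.
\end{gathered}\tag{4.2}
\]
By 2.3, after increasing $\Lambda_0$, $M\cap\{r\ge\Lambda_0\sqrt\delta\}$ consists of graphs of functions $u=(u_i)$ with
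$|u|\ls\sqrt\delta$. Wherever $M$ is such a graph with $|u|/r+|Du|$ small,
\[
|\Delta u|\ls|Du|^2|D^2u|+r|D^2u|+|Du|+|u|+\delta/r.\tag{4.3}
\]
Also $\partial_yu$ solves a linear elliptic system with scale-invariant bounds, whose right side is bounded by the last four terms of
(4.3). Interior estimates give
\[
\int_{r\ge\Lambda_0\sqrt\delta}|u|^2+r^2|Du|^2+r^4|D^2u|^2\ls\delta^2.\tag{4.4}
\]

\step{4.5 Projections.} For a $3$-plane $\tau$, let $J_i$ be the Jacobian of its projection to $P_i\times\R$, and put $e=1-\sum J_i$.
Let $\alpha$ be a $2$-plane in $\tau\cap\{y=0\}$, and let $\vartheta$ be the angle between $\tau$ and the $y$-axis. Let $s_i,t_i$ be the
singular values of the projection of $\alpha$ to the block $z_i$. Then $J_i=s_it_i\cos\vartheta$ and $\sum_{i\ge0}(s_i^2+t_i^2)=2$, so
\[
e=1-\cos\vartheta+\tfrac12\cos\vartheta\,\Bigl(s_0^2+t_0^2+\textstyle\sum_{i\ge1}(s_i-t_i)^2\Bigr)\ge0.\tag{4.6}
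\]
Hence the diagonal blocks of the orthogonal projection $\pi$ onto $\tau$ satisfy
\[
|\pi^{00}|+|\pi^{yy}-\textstyle\sum J_i|+\sum_{i\ge1}|\pi^{ii}-J_iI|\ls e+m\sqrt e,\tag{4.7}
\]
with $m=1$ in general, and $m=|Du|$ on a graph over some $P_k\times\R$. For the block $k$ itself, use that the pullbacks to $\alpha$ of the
metrics of all the blocks add up to the metric of $\alpha$.

Let $Z_t=\{r\le1,\ |y|\le t\}$, $t\le14$. Call a cycle $S$ in $Z_t$ \emph{admissible} if it agrees with $M$ near $\partial Z_t$, lies within
$C\sqrt\delta$ of $\CC$, and for $r\ge\Lambda_0\sqrt\delta$ consists of $q$ graphs $u^S$ with $|Du^S|\le1$. Let $n_i$ be the multiplicity of its
projection to $P_i\times\R$, and set
\[
\begin{gathered}
\cE(S)=|S|-2\pi qt=\int_Se+\sum\int(n_i-1),\qquad\cF(S)=\int_Se+\sum\int|n_i-1|,\\
\|S\|^2=\int|u^S|^2+r^2|Du^S|^2 .
\end{gathered}
\]
Since $|u|\ls\delta$ at $r=1$, $n_i$ is odd unless $|z_i|\ls\delta$. Thus $\cE\le\cF\le\cE+C\delta^2$.

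\begin{state}{4.8 Lemma.}
For admissible $S$, with a constant independent of $S$,
\[
|S|_g=\mathrm{const}+\cE(S)-\int H\cdot u^S+o(1)\bigl(\cF(S)+\|S\|^2+\delta^2\bigr).
\]
\end{state}

\noindent\textbf{Proof:} Let $\theta_i(z_i,y)$ be the $g$-area density of $P_i\times\R$, and put
$\mathcal R=|\tau|_g-1-\sum(\theta_i-1)J_i$. Then
\[
|S|_g=|S|+\sum\int(\theta_i-1)n_i+\int_S\mathcal R ,
\]
and the middle term is a constant plus $o(1)\cF(S)$. Write $\tr_i$ for the trace over $P_i\times\R$. By (4.7) and the block form of $g^1$, the
part of $\mathcal R$ that is linear in $x$ equals
\[
\tfrac12\textstyle\sum_iJ_i\tr_ig^1(x-z_i)+g^1_{yx}\cdot\pi^{yx}+o(1)|x|(e+m\sqrt e).
\]
Here $\frac12\tr_ig^1(x-z_i)=-H(0,y)\cdot(x-z_i)=O(\delta\sqrt\Phi\,|x|)$. The rest of $\mathcal R$ is $o(1)|x|^2$.

On $\{r\le\Lambda_0\sqrt\delta\}$ we get $|\mathcal R|\le o(1)(\delta+e)$. The area of $S$ there is at most $\cF(S)+C\delta$, so this region
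contributes an acceptable error.

On the $k$th graph we have $J_i\ls|Du|^2$ for $i\ne k$, and $\pi^{yx}=\partial_yu+O(|\partial_yu||Du|)$, and $|\partial_yu|^2\ls e$. Expand the
terms of second order in $x$ by Taylor's formula in $(u,Du)$. Then $\mathcal R$ times the area element is
\[
\ell(u,Du)+o(1)\bigl(e+|u|^2+r^2|Du|^2\bigr),
\]
where the linear term $\ell$ is the integrand of the first variation of $g$-area at $P_k\times\R$. Integrate $\ell$ by parts. Its coefficient of
$D_zu$ is $o(1)r^2$, so the boundary term at $r=\Lambda_0\sqrt\delta$ is $o(\delta^2)$. The other boundary terms do not depend on $S$.\qed

\begin{state}{4.9 Lemma.}
$\cF(M\cap Z_{12})\ls\delta^2$. In particular $\int|\partial_yu|^2\ls\delta^2$ there.
\end{state}

\noindent\textbf{Proof:} Let $f(t)=\cF(M\cap Z_t)$, and take $12\le s<t\le14$ with $t-s\ge\delta^{1/3}$. Let $\chi(r)$ be $1$ for $r\le\frac14$
and $0$ for $r\ge\frac12$. Form $\widehat M$ by replacing $u$ with $\chi u$ and continuing by the planes. Dilate the slice of $\widehat M$ at height
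$y$ by $\lambda(y)\in[0,1]$, where $\lambda=0$ for $|y|\le s$, $\lambda=1$ near $|y|=t$, and $|\lambda'|\le2/(t-s)$. Finally add $(1-\chi)u$ to the
graph functions. This gives an admissible $S$ with $\|S\|\ls\delta/(t-s)$.

A unit tangent $3$-vector $\partial_y\wedge\tau'+\tau''$ is carried to $\lambda^2(\partial_y\wedge\tau'+\lambda'x\wedge\tau'+\lambda\tau'')$. The
length of the latter is at most $\lambda^2(1+Ce+C\lambda'^2|x\wedge\tau'|^2)$. Also $\int|x\wedge\tau'|^2\ls\delta^2$, by (4.4) and because the
inner region has area $O(\delta)$ by monotonicity. So $\cE(S)\ls f(t)-f(s)+\delta^2(t-s)^{-2}$.

By minimality and Lemma 4.8, $f(t)$ obeys the same bound. Hence $f(s)\le\theta f(t)+C\delta^2(t-s)^{-2}$ for a fixed $\theta<1$. Iterate with
steps proportional to $\theta^{n/6}$ until they reach $\delta^{1/3}$. At that point $\theta^n\ls\delta^2$, and $f(14)\ls1$.\qed

\section{Proof of Theorem 3.1}

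\step{Step 1. The smooth part.} For $r\ge\delta^{1/10}$, interior estimates give $|D^nu|\ls\delta r^{-3/2-n}$, $n\le2$. By (4.3), (4.4), Lemma 4.9 and
the system for $\partial_yu$, we have $\int r^2|\Delta_zu|^2\ls\delta^2$ on this region, for $|y|\le11.5$.

Let $\bar u(r,y)$ be the angular mean of $u$. In each slice solve $\Delta_zv=\Delta_z(u-\bar u)$ among functions of angular mean zero. Hardy's
inequality for such functions gives $\int|D_zv|^2+r^{-2}|v|^2\ls\int r^2|\Delta_zu|^2$. Expand the harmonic function $u-\bar u-v$ in a Fourier
series. Its growing modes, and its modes that decay at least like $r^{-2}$, have Dirichlet integral on $\delta^{1/100}\le r\le\frac12$ controlled by
its squared $L^2$ norm on $r\ge\delta^{1/10}$. Absorbing them into $v$, we obtain on this smaller region
\[
u=\bar u+\text{dipole}+v,\qquad\int|D_zv|^2\ls\delta^2 .
\]

Let $u^k$ be the $z_k$-component of $u$. By (4.6),
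\[
|D_zu^0|^2+\textstyle\sum_{k\ge1}\min\{|\partial u^k|,|\bar\partial u^k|\}^2\ls e+|Du|^6 .
\]
On a circle, $\partial(\bar u^k+\text{dipole})$ has the form $\frac12\bar u^k_re^{-i\theta}+\text{const}\cdot e^{-2i\theta}$. Its modulus is at least
$\frac14|\bar u^k_r|$ on three quarters of the circle. The same is true for $\bar\partial$. So Lemma 4.9 gives
\[
\int_{\delta^{1/100}\le r\le1/2}|\bar u_r|^2\ls\delta^2.\tag{5.1}
\]

Let $\chi_0$ be a smooth function of $\Phi^{-1}\log r$ rising from $0$ at $r=\delta^{1/100}$ to $1$ at $r=\delta^{1/200}$. Then
$\|D\chi_0\|_{L^2}\ls\Phi^{-1/2}$. Take the first variation of the graph of $\chi_0u$ in a direction $\varphi$, and subtract that of $M$ in the
direction $\chi_0\varphi$, which is zero. The result is
\[
-\int(D\chi_0\cdot Du)\cdot\varphi(0,y)+O\Bigl(\int|D\chi_0|(|u|+r|Du|)+\delta^{1+1/200}\Bigr)\|\varphi\|_{C^1}.
\]
The first integral involves only $\bar u_r$. By (4.4) and (5.1) the whole expression is $O(\delta\Phi^{-1/2})\|\varphi\|_{C^1}$.

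In the original coordinates these surfaces are the graphs of a system $w+\hat v$ over $B_{11}$, with $\|\hat v\|_{L^2}\ls\delta$ and
$\|\hat v\|_{C^2}\ls\delta^{9/10}$. So the linearization of $\cM$ at $w$, applied to $\hat v$, is $O(\delta\Phi^{-1/2})$ in $W^{-3,2}$. It is
$O(\delta^2)$ in every $C^n$ on compact sets away from the axis. By linear elliptic theory, on a slightly smaller ball $\hat v$ is the sum of a Jacobi
field of size $O(\delta)$ and a term that is $O(\delta\Phi^{-1/2})$ in $W^{-1,2}$, and in $C^n$ away from the axis. Add the Jacobi field to $w$, and
correct by $O(\delta^2)$ to get a minimal system $w'$. This proves (i).

We may now choose $\rho\to0$ so slowly that $\rho\ge\Phi^{-1/100}$ and
\[
|u|+|Du|\ls\delta,\qquad\dist(X,G(w'))=o(\delta)\qquad\text{where }r\ge\rho^2.\tag{5.2}
\]
Let $\chi$ be a logarithmic cutoff, equal to $1$ for $r\le\rho^2$ and to $0$ for $r\ge\rho$. Form $\widehat M$ by replacing $u$ with $\chi u$. Both
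$\chi u$ and $(1-\chi)u$ have Dirichlet integral $o(\delta^2)$ on $\rho^2\le r\le\rho$. By 4.5, the area excess over the planes of almost every slice
$\widehat M_y$ is nonnegative. Its integral in $y$ is $O(\delta^2)$.

\step{Step 2. Good slices.} Call $y\in(-10,10)$ \emph{$K$-good} if $\widehat M_y$ is a slice in the sense of chains, has area excess at most
$K\delta^2$, and
\[
\int_{r\le1,\ |y'-y|<s}\bigl(e+\dist^2(X,\CC)\bigr)\,d\mu\le K\delta^2s\qquad(0<s<1).
\]
By the maximal inequality the remaining $y$ have measure $O(1/K)$. Define the neck scale $\eps$ by
\[
\eps^2=\delta\,\bigl(2/(\pi\Phi)\bigr)^{1/2}.
\]

\begin{state}{5.3 Lemma.}
Fix $K$ and a sequence of $K$-good heights $y$. Along a subsequence, $\eps^{-1}(M-(0,y))\to\Sigma(c)\times\R$ for some $c\in\cX$. For
$C\eps\le r\le\frac14$ the slice at $y$ consists of graphs
\[
u_i=\eps^2(c_i+o(1))z/|z|^2+v_i,\qquad|v_i|+r|D_zv_i|\le C\bigl(\eps^3r^{-2}+\delta r^{-1/4}\bigr).
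\]
Here the constants may depend on $K$.
\end{state}

\noindent\textbf{Proof:} Fix a small $\theta$. Let $\eps'\ge\eps$ be the least number such that in $\{r\ge\eps',\ |y'-y|\le r/2\}$ the set $M$ consists of
$q$ graphs with $|u|/r+|Du|\le\theta$. Then $\eps'\ls\sqrt\delta$. Since $y$ is good, interior estimates give $|u|+|\partial_yu|\ls\delta/r$ and
$|\partial_y^2u|\ls\delta/r^2$ for $r\ge2\eps'$. Let $U(r)$ be the supremum of $|u|$ over $r/2\le|z|\le2r$ in the slice. Then
$r|Du|+r^2|D^2u|\ls U+\delta$, and (4.3) becomes
\[
|\Delta_zu|\ls|Du|^2|D^2u|+\delta r^{-2}\ls(\theta^2U+\delta)r^{-2}.
\]

We use two standard facts about the annulus $4\eps'\le r\le\frac12$. First, if $|F|\le r^{-2-\gamma}$, with $\gamma>0$ not an integer, then $\Delta v=F$ has a
solution with $|v|+r|Dv|\le C_\gamma r^{-\gamma}$. Second, suppose a harmonic function is bounded by $b_0$ for $r\le8\eps'$ and by $b_1$ for $r\ge\frac14$,
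and put $b_2=b_0+b_1\Phi$. Then it is a dipole with coefficient $O(b_2\eps')$, plus $O(b_2(\eps'/r)^2+b_1\log(1/r))$.

Let $S=\sup r^{1/2}U$. With $\gamma=\frac12$ these facts give $S\ls\theta^2S+\eps'^{3/2}$, so $S\ls\eps'^{3/2}$. Hence
$|\Delta_zu|\ls\eps'^{9/2}r^{-11/2}+\delta r^{-2}$. Applying them again with $\gamma=\frac72$ and $\gamma=\frac14$, we get
\[
u=\text{dipole}+O(\eps'^3r^{-2}+\delta r^{-1/4}),
\]
with the corresponding gradient bound. The $L^2$ norm of $u$ on the part $r\ge\delta^{1/4}$ of the slice is $O(\delta)$. So the dipole coefficient is
$O(\delta\Phi^{-1/2})=O(\eps^2)$.

Blow up at scale $\eps'$. Since $\delta\ll\eps'$, the limit has $e=0$. So it is $\Sigma\times\R$, where $\Sigma$ is a $2$-dimensional minimizer with $q$
graphical ends that decay like $1/r$. By monotonicity $|\Sigma\cap B_R|\le q\pi R^2$, while its projection to each $P_i$ covers an area $\pi R^2-O(R^{-2})$.
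So each projection has multiplicity one almost everywhere.

By 1.2, $\Sigma$ is immersed. On each connected piece the $z_i$ are harmonic, and weakly conformal by (4.6). If the piece contains the $i$th end, then $z_i$ is
an open map, hence injective. So the piece is a punctured sphere, on which $z_i$ is a M\"obius function or the conjugate of one. It tends to $0$ at every other
end, so there is at most one other end. The remaining coordinates are bounded and tend to $0$, so they vanish. The piece is therefore a plane $P_i$ or a conic,
and $\Sigma=\Sigma(c)$ for some $c\in\cX$.

If $\eps'/\eps\to\infty$ then $c=0$, and smooth convergence away from the axis contradicts the choice of $\eps'$. So $\eps'\ls\eps$.\qed

\step{Step 3. Convergence.} Let $\eps^2c^\delta(y)z/|z|^2$ be the orthogonal projection of $u(\cdot,y)$ onto the dipoles in
$L^2(\Phi\sqrt\delta\le r\le\rho^2)$. On this annulus $\eps^2cz/|z|^2$ has squared norm $(1+o(1))\delta^2|c|^2$, and $Du\to0$ uniformly. By (4.6) and
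Bessel's inequality, for each interval $I$,
\[
\cE\bigl(\widehat M\cap\{y\in I\}\bigr)\ge\bigl(\tfrac12-o(1)\bigr)\delta^2\int_I|(c^\delta)'|^2.\tag{5.4}
\]
So a subsequence of $c^\delta$ converges to some $c$, uniformly and weakly in $W^{1,2}$. By Lemma 4.9 the functions
\[
y\mapsto\delta^{-1}\bigl\|u(\cdot,y)-\eps^2c^\delta(y)z/|z|^2\bigr\|_{L^2(\Lambda_0\sqrt\delta\le r\le\rho)}\tag{5.5}
\]
are equicontinuous. By Lemma 5.3 they tend to $0$ at $K$-good heights. Since $K$ is arbitrary, they tend to $0$ uniformly, and $c$ takes values in $\cX$.

It follows that $|u|\ls\delta/r$. It also follows that any blow-up at scale $\sqrt\delta$ about a point of the axis is a cylinder that agrees with $\CC$ for
$r>\Lambda_0$. Its cross-section has area at least $q\pi R^2$ in large balls, so by monotonicity the cylinder is $\CC$. Hence $\sup_M\dist^2(X,\CC)=o(\delta)$.
The region $r\le\Lambda_0\sqrt\delta$ has area $O(\delta)$, so it contributes $o(\delta^2)$ to the integral of the squared distance. Now $G(w')$ is within
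$O(\delta)$ of $\CC$ in the present coordinates, so (5.2) and (5.5) give (ii).

\step{Step 4. Minimality of $c$.} Consider families $S_t$, $0\le t\le1$, of $2$-cycles that agree with the planes for $r\ge\rho$. Call such a family
\emph{negligible} if the area excess of $S_t$ is $O(\delta^2)$ and its normal velocity has $L^2$ norm $o(\delta)$. Slices moving with normal velocity $V$ sweep
out area at most $\iint\sqrt{1+|V|^2}$. So a negligible family, traversed in a $y$-interval whose length tends to $0$ slowly enough, contributes $o(\delta^2)$ to
$\cE$.

Let $\widehat\Sigma(c)$ be $\eps\Sigma(c)$, cut off to the planes in $\rho/2\le r\le\rho$. Its area excess is $O(\eps^4/\rho^2)=o(\delta^2)$. We claim that a good
slice $\widehat M_y$ can be joined by negligible families to $\widehat\Sigma(c)$, with $c$ as in Lemma 5.3.

The conics of $\Sigma(c)$ are smooth and disjoint from its other pieces. So the slice is the sum of one smooth annulus for each conic and a remaining cycle $S^0$.
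We deform these separately. The dipole coefficients of $S^0$ are $o(\eps^2)$, so $\int_{S^0}|x^\perp|^2=o(\delta^2)$. The dilations $tS^0$ therefore form a negligible
family ending at the unmatched planes.

Consider an annulus, say for the conic $z_1z_2=\text{const}$. First contract all the other coordinates linearly to $0$. This does not increase area, and by Lemma 5.3
its velocity is $o(\delta)$ in $L^2$. We are left with an annulus in $\C^2$ whose tangent planes are nearly complex. Let $\omega$ be the K\"ahler form and
$\Omega=dz_1\wedge dz_2$. By Stokes' theorem the area excess of such an annulus is $\int(1-\omega(\tau))$, which is comparable to $\int|\Omega(\tau)|^2$. So
$\int|\Omega(\tau)|^2\ls\delta^2$.

On the second end write $z_1=\gamma/z_2+\gamma'/\bar z_2+v$, where $|\gamma|$ is comparable to $\eps^2$. The bound $\|\bar\partial z_1\|_{L^2}\ls\delta$, used where
$r$ is comparable to $\delta^{3/10}$, gives $|\gamma'|\ls\delta^{6/5}$. Put $f=z_1z_2$. Then $|f-\gamma|+r|\nabla f|=o(|\gamma|)$ on the core, and on the second end as
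far as $r=2\delta^{1/10}$. Moreover
\[
|f-\gamma|+r|\nabla f|\ls\delta^{43/40}\qquad\text{on the second end for }\delta^{1/10}\le r\le2\delta^{1/10}.\tag{5.6}
\]
Let $\eta(|z_2|)$ rise from $0$ to $1$ across this last range. Put $f_t=\gamma+t(f-\gamma)$, and move the annulus by
\[
(z_1,z_2)\mapsto\bigl(z_1(f_t/f)^{\eta},\ z_2(f_t/f)^{1-\eta}\bigr).
\]
This means $(z_1,f_t/z_1)$ where $\eta=0$, and $(f_t/z_2,z_2)$ where $\eta=1$. Along the annulus the map is $C^1$ close to the identity, and it pulls $\Omega$ back to
\[
t\,\Omega+t\log(f_t/f)\,d\eta\wedge df .
\]
By (5.6) the last term has $L^2$ norm $O(\delta^{21/20}\sqrt\Phi)=o(\delta)$. So the area excess remains $O(\delta^2)$. The normal velocity is $O(|f-\gamma|/r)$, whose
$L^2$ norm is $o(\delta)$ by Lemma 5.3. At $t=0$ we reach the conic $f=\gamma$. Cut off the added dipoles in $\rho/2\le r\le\rho$, and finally adjust $\gamma$ by
$o(\eps^2)$. This proves the claim.

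Now take good heights converging to $y_1<y_2$, and a piecewise linear path $\tilde c$ in $\cX$ that agrees with $c$ at $y_1$ and $y_2$. Between these heights replace
$\widehat M$ by the slices $\widehat\Sigma(\tilde c(y))$, slightly reparametrized to leave room for the negligible families at the two ends. Call the result $\widehat S$.
The conic $z_1z_2=\gamma$ moves with normal speed $|d\gamma/dy|/|x|$, and the integral of $|x|^{-2}$ over its part $r\le\rho$ is $2\pi\log(\rho^2/|\gamma|)$. So between
the two heights
\[
\cE(\widehat S)\le\tfrac12\delta^2\int_{y_1}^{y_2}|\tilde c'|^2+o(\delta^2).
\]
Add $(1-\chi)u$ to the graph functions of $\widehat S$. This gives an admissible $S$ with $\cF(S)+\|S\|^2=O(\delta^2)$. All the functions involved have Dirichlet integral
$o(\delta^2)$ on $\rho^2\le r\le\rho$, so
\[
\cE(S)-\cE(M)=\cE(\widehat S)-\cE(\widehat M)+o(\delta^2).
\]
By (4.2), (5.5) and $\int\psi'\,dr=-1$,
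\[
\int H\cdot(u^S-u)=-2\pi\eps^2\int_{y_1}^{y_2}\sum_i\langle A_i,\tilde c_i-c_i\rangle+o(\delta^2)=\delta^2\int_{y_1}^{y_2}b\cdot(\tilde c-c)+o(\delta^2).
\]
Since $|M|_g\le|S|_g$, Lemma 4.8 and (5.4) give
\[
\int_{y_1}^{y_2}\tfrac12|c'|^2-b\cdot c\ \le\ \int_{y_1}^{y_2}\tfrac12|\tilde c'|^2-b\cdot\tilde c .
\]

The available endpoints $y_1,y_2$ are dense, since $K$ is arbitrary. Piecewise linear paths are dense among $W^{1,2}$ paths in $\cX$ with given endpoints. To see this,
replace each conformal or anticonformal component $\xi$ by $(1-t/|\xi|)_+\xi$. Incompatible components then have disjoint compact supports, so a fine linear interpolation
stays in $\cX$, and short segments restore the endpoints. Thus $c$ is a minimizer.\qed

\section{Proof of Theorem 3.2}

We first record the case $b=0$ of Theorem 3.1 in quantitative form. It follows from 3.1 and 2.7(ii) by contradiction.

\begin{state}{6.1 Corollary.}
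Let $\eta>0$. Suppose that $M$ and a minimal system $w$ are sufficiently close to $\CC$ in $B_{20}$, and that
$d=h(M,w;B_{16})+\|(a,\beta)\|_{C^{12}[-16,16]}$ is sufficiently small, depending on $\eta$. Then there is $w'$ as in {\rm3.1(i)}, with $\delta=d$, such that
\[
h(M,w';B_8)\le C_0\,h\bigl(M,w';B_{1/2}((0,y_0))\bigr)+\eta d\qquad(|y_0|\le2).
\]
The constant $C_0$ depends only on $N$.
\end{state}

\step{Step 1. Replacing the necks by small sources.} Put $\tau=e^{-k/(3p)}$. Let $\ell=\ell(N)$ be a large constant, to be fixed shortly. For $j\ge0$, and as long as
$\rho_j\le5$, put
\[
\rho_j=\tfrac18\sigma(1+\ell/k)^j,\qquad\lambda_j=\ell\rho_j/k.
\]
Take as centers the points $p_1(\pm\rho_j)$ of the system given by (i) at radius $\max\{\sigma,4\rho_j\}$, and rescale about them by $\lambda_j$. At each center choose a
$C\kappa$-flat minimal system that minimizes, up to a factor $2$, the quantity $d$ of Corollary 6.1. Let $d_j$ be the larger of the two values, and let $\bar d_j$ be the
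maximum of $d_i$ over $|i-j|\le100$. By (i), (ii) and interpolation,
\[
d_j\le\tau,\qquad\text{and}\qquad d_j\le\sigma^{Ak/3}\ \text{ if }\rho_j\le\sigma/4 .
\]

Let $w_j'$ be the systems given by Corollary 6.1, and let $t_j$ be the larger of their heights in the rescaled $B_8$. By 2.3, adjacent systems differ by
$O(d_j+d_{j+1})$. Away from the axis, 3.1(i) improves this by a factor $C(p/k)^{1/2}$. Their difference solves a linear analytic elliptic system. So by the two-constants
theorem it is at most $\zeta(d_j+d_{j+1})$ in $C^{20}(B_5)$, where $\zeta=C(p)k^{-\alpha}$ and $\alpha=\alpha(N)>0$.

Use a partition of unity at the scales $\lambda_j$ to patch together the systems $w_j'$ near the centers, the system of (ii) for $|y|\le\sigma/8$, and $M$ itself at
distance at least $\lambda_j$ from the curve $p_1$. This produces a system $w$ over $B_4$ with
\[
\cM(w)=f_{\rm in}+\textstyle\sum_jf_j,\qquad|D^nf_j|\ls\zeta\bar d_j\lambda_j^{-1-n}\quad(n\le16).
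\]
Here $f_j$ is supported within $3\lambda_j$ of the two centers. The term $f_{\rm in}$ is supported in $B_{\sigma/4}$ and has scaled norm $O(\sigma^{Ak/3})$.

Let
\[
S=\max_j\ d_j\,\rho_j^{1/2-k}.
\]
We shall show that $S\le(5/4)^k$. Corollary 6.1 gives $t_j\le Ct_{j-1}+(\eta+C\zeta)\bar d_j$. Fix $\ell$ with $Ce^{-\ell}<\frac14$. Iteration gives
\[
t_j\ls\bigl((\eta+\zeta)S+1\bigr)\rho_j^{k-1/2}.\tag{6.2}
\]
Put
\[
F(w)(y)=\bigl(k\,a(y),\ y\,\beta(y)\bigr),\qquad|F|_*(y)=\textstyle\sum_{n\le12}(|y|/k)^n|F^{(n)}(y)|.
\]
As a competitor for $d_j$ use the minimal system that has the boundary values of $w$ on the rescaled $B_{20}$. With (6.2) this gives, for $\sigma/4\le\rho_j\le1$,
\[
d_j\ls\bigl((\eta+\zeta)S+1\bigr)\rho_j^{k-1/2}+\rho_j^{-1}\sup_{||y|-\rho_j|\le20\lambda_j}|F(w)|_*.\tag{6.3}
\]

\step{Step 2. Removing the sources one at a time.} Let $J$ be the last index with $\rho_J\le1$. For $0\le j\le J$ we solve
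\[
\cM(w^j)=\textstyle\sum_{i\ge j}f_i\ \text{ in }B_4,\qquad w^j=w\ \text{ on }\partial B_4 .
\]
We use the scale-invariant $C^{16,1/2}$ norm $\|\cdot\|_j$ with length scale $R=\max\{|X|,\rho_j\}$ and weight $(R/\rho_j)^{1/2}$. In this norm the Dirichlet problem for the
Laplacian of $\R^3$ is invertible uniformly in $j$. The same is then true for the linearizations of $\cM$ that occur, since they are $O(\kappa)$ perturbations.

Write $\tau'$ for any quantity $O(k^C\tau)$. Replace $w$ in $B_{\rho_j/4}$, using a cutoff, by the system from (i). This gives an approximate solution, whose error is
supported in $B_{2\rho_j}$. The contraction mapping principle then gives $w^j$, at distance $\tau'\rho_j$ in $\|\cdot\|_j$. If $A$ is large, $|F(w)-F(w^0)|_*\le\sigma^{Ak/4}$.

Fix $j<J$. Write $\rho=\rho_j$, $\lambda=\lambda_j$, $m=\zeta\bar d_j\rho$, and
\[
\Delta_j=F(w^j)-F(w^{j+1}).
\]
Let $P$ be the system from (i) at radius $R_0\rho$. Let $L$ be the linearization at $P$, and let $v=Ef_j$ be the potential formed with the fundamental solution 2.5. On
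$B_{4\rho}\setminus B_{2\rho}$ we have $|v|\ls m/k^2$.

The difference $w^j-w^{j+1}$ solves a linear system with right side $f_j$. On $B_{4\rho}$ its coefficients differ from those of $L$ by $\tau'$, after scaling. Subtract from
this difference a cutoff of $v$ that equals $v$ on $B_{2\rho}$, and invert. What is left has $\|\cdot\|_j\ls m/k^2$. Hence for real $|y|\le1$,
\[
|\Delta_j|_*\ls\frac{m\lambda}{\lambda+||y|-\rho|}+\frac mk.\tag{6.4}
\]
Moreover, on $B_{3\rho/2}$,
\[
w^j-w^{j+1}=v+\tilde v+O(\tau'm),\qquad L\tilde v=0,\qquad|\tilde v|\ls m/k^2 .\tag{6.5}
\]

Let $\Delta_j^1$ be the derivative of $F$ at $P$ in the direction $v+\tilde v$. Put $\rho'=\rho-C'\lambda$, with $C'$ a large constant. Take complex $|y|\le\rho'$, a point
$X=(\zeta_i(y),y)$ of the curve of $P$, and $X'$ in the support of $f_j$ near the height $\pm\rho$. Then 2.5 shows that $\Gamma(X,X')/(y\mp\rho)^2$ is close to $1$. Together
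with Lemma 2.4 for $\tilde v$, this shows that $\Delta_j^1$ is holomorphic on $|y|\le\rho'$, with $|\Delta_j^1|\ls m\lambda/\min_\pm|y\mp\rho|$. By Cauchy's formula,
\[
\text{the $n$th Taylor coefficient of $\Delta_j^1$ is }O\bigl(m\,k^{-1}(\log k)\,\rho'^{-n}\bigr).\tag{6.6}
\]

Let $\Delta_j^2=\Delta_j-\Delta_j^1$. By (6.5), $|\Delta_j^2|_*\le\tau'm$ for real $|y|\le\rho'$. Put $\eps=1/(20p)$. On $B_{(1-\eps)\rho}$ both $w^j$ and $w^{j+1}$ are minimal,
and within $\tau'\rho$ of $P$. If $\kappa$ is small depending on $\eps$, the map of Lemma 2.4 has bounded second derivative near $P$. Taylor's formula and (6.5) then give
\[
|\Delta_j^2|\le\tau'm\qquad\text{for complex }|y|<(1-2\eps)\rho.\tag{6.7}
\]

\step{Step 3. Summation.} Let $T$ denote the Taylor polynomial of degree $k$ at $0$. Take a real $y$ with $\sigma/8\le|y|\le0.85$, and put $u_j=\log(|y|/\rho_j)$.

If $|y|\le\rho'-\lambda$, estimate the tail of $\Delta_j^1$ by (6.6). Otherwise estimate $T\Delta_j^1$ by (6.6) and $\Delta_j$ by (6.4). In the same way, use (6.7) for the tail of
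$\Delta_j^2$ if $|y|\le(1-3\eps)\rho$, and for $T\Delta_j^2$ if not. Since $(\rho/\rho')^k\ls1$ and $m\ls\zeta S\rho^{k+1/2}$, the geometric series give
\[
|\Delta_j-T\Delta_j|_*\ls\zeta S\,|y|^{k+1/2}e^{-|u_j|/2}\Bigl(\frac{\log k}{k\min\{1,|u_j|+1/k\}}+\tau'e^{4\eps k}\Bigr).
\]
The $u_j$ have spacing about $\ell/k$, and $\tau'e^{4\eps k}$ is exponentially small in $k$. So the sum over $j$ is $O(\zeta\log^2k)\,S|y|^{k+1/2}$, independently of $\sigma$.

By Lemma 2.4, $F(w^J)$ is holomorphic and $O(k)$ on $|y|<0.9$. So $|F(w^J)-TF(w^J)|_*\le(6/5)^k|y|^{k+1/2}$. Also $F(w^0)$ is holomorphic and $O(k)$ on $|y|<\sigma/10$, and by (ii)
it is $O(\sigma^{Ak/4})$ on the real diameter. If $A$ is large, the two-constants theorem and Cauchy's estimates give $|TF(w^0)|_*\le|y|^{k+1/2}$. Since
$F(w^0)=F(w^J)+\sum_{j<J}\Delta_j$, we conclude that
\[
|F(w)|_*\ls\bigl(\zeta S\log^2k+(6/5)^k\bigr)|y|^{k+1/2}.\tag{6.8}
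\]

Now consider the index at which $S$ is attained. If $\rho_j\le\sigma/4$ then $S\le1$. If $\rho_j\ge0.82$ then $S\le0.82^{-k}$. In the remaining case (6.3) and (6.8) give
\[
S\le C(\eta+\zeta\log^2k)S+C(6/5)^k.
\]
Choose $\eta$ small and then $k$ large, recalling that $\zeta=C(p)k^{-\alpha}$. In all cases $S\le(5/4)^k$.

Thus $d_j\ls(0.69)^k$ whenever $\rho_j\le0.55$. It follows that in $B_{0.54}$, up to powers of $k$, the defect of $w$ and the scaled norms of $\cM(w)$ are $O(0.69^k)$, and $M$ and $G(w)$
are within $O(0.69^{k/2})$ of each other. Since $0.69<e^{-1/3}$, the minimal system with the boundary values of $w$ on $B_{0.53}$ has the required properties.\qed

\end{document}
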